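# Anti-resonances for monotone quasiperiodic operators: the transition at every phase and exact eigenfunction asymptotics

Claude

*Autonomous unpublished manuscript*

**Abstract.** Han, Jitomirskaya and Yang proved that eigenfunctions of the Maryland model decay at least at the rate $L-\delta$, where $\delta$ depends on the frequency and the phase. We extend this theorem to all anti-Lipschitz monotone potentials with integrable logarithm. For a class containing the Maryland model, we show that the resulting threshold is sharp for every irrational frequency and every phase. In the same class we replace the upper bound by an explicit two-sided asymptotic formula.

## 1. Introduction

We study the operator
$$
(H\phi)(j)=\phi(j+1)+\phi(j-1)+f(x+j\alpha)\phi(j)
$$
on $\ell^2(\mathbb Z)$. The function $f$ is real and $1$-periodic on $\mathbb R\setminus\mathbb Z$, and $\alpha$ is irrational with convergents $p_n/q_n$. A *phase* always means a real number outside $\mathbb Z+\alpha\mathbb Z$.

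Write $\|t\|=\operatorname{dist}(t,\mathbb Z)$ and $\beta=\limsup q_n^{-1}\ln q_{n+1}$. Let $L(E)$ be the Lyapunov exponent. For a nonzero solution of $H\phi=E\phi$ put
$$
U(k)=(\phi(k),\phi(k-1))^T,\qquad u(k)=\ln\|U(k)\|.
$$
Set $w=\sqrt{1+f^2}$ and $h=\ln w$. We use two hypotheses.

* **(M)** There is $\gamma>0$ with $f(t)-f(s)\ge\gamma(t-s)$ for $0<s<t<1$, and $\bar h:=\int_0^1h<\infty$.
* **(P)** $f(0+)=-\infty$, $f(1-)=+\infty$, and $\arctan f$ is Lipschitz on $(0,1)$.

Hypothesis (M) is assumed throughout. It requires no continuity.

The Maryland potential $\lambda\tan\pi(\theta+j\alpha)$ corresponds to $f(t)=-\lambda\cot\pi t$ and $x=\theta-\frac12$. It satisfies (M) and (P). So does $-\lambda\cot\pi t+g(t)$ for any Lipschitz $g$ with $\operatorname{ess\,inf}g'>-\pi\lambda$. So does every real periodic meromorphic $f$ with $0<f'<\infty$ on $(0,1)$.

### 1.1. The best previous results

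*The Maryland model.* Let
$$
\delta_{\rm Mar}=\limsup_{n\to\infty}q_n^{-1}\ln^+\big(q_{n+1}\|q_nx\|\big).
$$
This is the index $\delta(\alpha,\theta)$ of [JL1], which is nonnegative by [HJY, Lemma 5.1]. Jitomirskaya and Liu [JL1] proved that the spectrum is singular continuous on $\{L<\delta_{\rm Mar}\}$ and pure point on $\{L>\delta_{\rm Mar}\}$. In the second region, Han, Jitomirskaya and Yang [HJY, Theorem 1.2] proved
$$
\limsup_{|k|\to\infty}u(k)/|k|\le-(L(E)-\delta_{\rm Mar}).
$$
They note that this gives only an upper envelope, and they expect their mechanism to be useful for other unbounded potentials. They also announce a sequel on the full Maryland asymptotics, which to my knowledge has not appeared. Two-sided asymptotics are known for the almost Mathieu operator [JL2], which has no anti-resonances.

*Monotone potentials.* Under (M), Jitomirskaya and Kachkovskiy [JK1] proved localization on $\{L>\beta\}$ for every phase. This threshold is sharp for almost every phase [JK2]. The recent extensions to potentials with flat pieces [JLS] and to long-range hopping [C] also have thresholds that do not depend on the phase. For unbounded $f$, positivity of $L$ is known at almost every energy, and at all energies if $\gamma>2e$; see [K, JK1].

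*Meromorphic potentials.* Jitomirskaya and Yang [JY] excluded eigenvalues below a phase-dependent threshold.

### 1.2. New results

Define
$$
W_{n,\ell}=\max_{\ell q_n\le j<(\ell+1)q_n}w(x+j\alpha),\qquad
\delta_f=\limsup_{n\to\infty}\frac1{q_n}\sup_{\ell\in\mathbb Z}\ln^+\frac{q_{n+1}}{(1+|\ell|)W_{n,\ell}}. \tag{1.1}
$$
Clearly $0\le\delta_f\le\beta$. For the Maryland model $\delta_f=\delta_{\rm Mar}$, by Proposition 4 below.

**Theorem 1.** *Assume (M), and let $\alpha$ and the phase $x$ be arbitrary. If $L(E)>\delta_f$, every nonzero polynomially bounded solution of $H\phi=E\phi$ satisfies*
$$
\limsup_{|k|\to\infty}u(k)/|k|\le-(L(E)-\delta_f).
$$
*In particular, $H$ has pure point spectrum on $\{L>\delta_f\}$.*

This contains the decay theorem of [HJY] and, for $x\notin\mathbb Z+\alpha\mathbb Z$, the localization theorem of [JK1].

**Theorem 2.** *Assume (M) and (P), and let $\alpha$ and the phase $x$ be arbitrary.*

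*(a) $L(E)>0$ for every $E\in\mathbb R$. This part needs only (M) and $f\notin L^1(0,1)$.*

*(b) The spectrum is purely singular continuous on $\{L<\delta_f\}$ and pure point on $\{L>\delta_f\}$.*

*(c) Every eigenfunction satisfies $\limsup_{|k|\to\infty}u(k)/|k|=-(L(E)-\delta_f)$. In particular, no eigenfunction with $L(E)=\delta_f$ decays exponentially.*

To state the asymptotics, define for a finite interval $I\subset\mathbb Z$
$$
\rho(I)=\sum_{j\in I}\big(L(E)+h(x+j\alpha)-\bar h\big). \tag{1.2}
$$
We abbreviate $\rho([a,b))$ to $\rho[a,b)$, and likewise for other intervals. Put $d(j,k)=d(k,j)=\rho[j,k)$ for $j\le k$. For $k\ne0$ let
$$
\Phi(k)=\min_{j\in\mathbb Z,\ j/k\ge1}\Big\{d(0,j)+d(j,k)+\sum_{i=1}^{|j|}\ln|2\sin\pi i\alpha|\Big\}.
$$
The first two terms are the cost of tunnelling out to $j$ and back to $k$. The last term accounts for the frequency resonances passed on the way out.

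**Theorem 3.** *Assume (M) and (P), and let $\alpha$ and the phase $x$ be arbitrary. Every eigenfunction with $L(E)>\delta_f$ satisfies*
$$
u(k)=-(1+o(1))\,\Phi(k)\qquad(|k|\to\infty).
$$

For the Maryland model, put $c_i=|2\cos\pi(\theta+i\alpha)|$. Theorem 3 then says that, as $k\to+\infty$,
$$
\|U(k)\|=\left(\max_{j\ge k}\ e^{-(2j-k)L(E)}\,
\frac{\prod_{i=0}^{j-1}c_i\ \prod_{i=k}^{j-1}c_i}{\prod_{i=1}^{j}|2\sin\pi i\alpha|}\right)^{1+o(1)}. \tag{1.3}
$$
This holds on the whole parameter range of the upper bound in [HJY], including $\beta=\infty$.

The index $\delta_f$ is easy to evaluate in the main examples.

**Proposition 4.**

*(i) Under (P), $\delta_f=\limsup q_n^{-1}\ln^+(q_{n+1}/W_{n,0})$.*

*(ii) If also $w(t)\asymp\|t\|^{-s}$ with $s\ge1$, then $\delta_f=\limsup q_n^{-1}\ln^+(q_{n+1}\|q_nx\|^s)$.*

*(iii) If $w(t)\ge c\|t\|^{-s}$ with $0<s<1$, then $\delta_f\le(1-s)\beta+s\delta_{\rm Mar}$. Under (P), $\delta_f\le\delta_{\rm Mar}$.*

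*(iv) For every $\alpha$, the phases with $\delta_{\rm Mar}=0$ form an uncountable dense set.*

Thus, under (M) and (P), every irrational frequency has an uncountable dense set of phases with Anderson localization on all of $\mathbb R$. No largeness of the coupling is needed.

We do not decide when a critical energy, where $L(E)=\delta_f$, is an eigenvalue. We also do not claim that $\delta_f$ is sharp without (P).

### 1.3. Method and credit

At scale $q=q_n$, a pigeonhole argument finds a progression $a+q\mathbb Z$ whose complementary boxes are nonresonant over a range comparable to $q_{n+1}$. Eliminating these boxes gives an exact Jacobi equation on the progression. Its hopping terms record the large values of the potential, and its diagonal grows at least linearly.

Counting eigenvalue crossings in the phase comes from [K, JK1], and the compression argument in Lemma 3.1 also appears in [C]. A Schur complement over $q-1$ sites is used in [JS] to open gaps of periodic approximants. Lemma 2.1 is a soft form of the trigonometric product estimate of [AJ]. The proof of Theorem 2 uses an identity from Kotani theory [S] and a Gordon argument as in [JL1, JY].

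Besides textbook linear algebra and equidistribution, we use two results about discrete Schrödinger operators on $\mathbb Z$ with an arbitrary real potential $V$.

* Spectrally almost every energy has a nonzero polynomially bounded solution (Schnol's theorem [B]).
* If $V$ is unbounded on both half-lines, there is no absolutely continuous spectrum [SS].

## 2. Growth estimates

Fix $E\in\mathbb R$ and write $L=L(E)$. Let $H_I(y)$ be the restriction to $I$ of the operator with phase $y$, and let $P_I(y,z)=\det(H_I(y)-z)$, with $P_\emptyset=1$. Let $\rho_y$ denote (1.2) with $y$ in place of $x$.

The transfer matrix $A_I(y,z)$ is the ordered product over $j\in I$ of
$$
\begin{pmatrix}z-f(y+j\alpha)&-1\\1&0\end{pmatrix}.
$$
Up to sign, its nonzero entries are $P_I$ and the determinants obtained by deleting one or both endpoints of $I$. By subadditivity,
$$
L(z)=\lim_M\frac1M\int_0^1\ln\|A_{[0,M)}(y,z)\|_{\rm HS}\,dy,
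$$
and the limit is also the infimum over $M$.

At scale $n$ write $q=q_n$, $q'=q_{n+1}$ and $\eta=q_n\alpha-p_n$. Then
$$
\frac1{2q'}<|\eta|<\frac1{q'},\qquad \|j\alpha\|>\frac1{2q}\quad(0<|j|<q). \tag{2.1}
$$
Errors such as $o(q)$ refer to $n\to\infty$. They may depend on the fixed data $f,\alpha,x,E,\phi$, but are uniform in the auxiliary phase $y$ and in all sites and indices.

We repeatedly use that Birkhoff averages of a Riemann integrable function over an irrational rotation converge uniformly. Applied to $\min(h,T)$ with $T$ large, this gives, for every $\varepsilon>0$,
$$
\rho_y(I)\ge(L-\varepsilon)|I|-C_\varepsilon. \tag{2.2}
$$

**Lemma 2.1.** *Let $g=h$ or $g(t)=-\ln|\sin\pi t|$. Uniformly in $y\in\mathbb R$ and $|I|\le q$,*
$$
\sum_{j\in I,\ \|y+j\alpha\|\ge1/(8q)}g(y+j\alpha)=|I|\int_0^1g+o(q).
$$

*Proof.* By (2.1) at most one site of $I$ is omitted, so the assertion holds for $\min(g,T)$.

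For each $t\in(0,1)$ we have $g\ge g(t)$ on at least one of $(0,t)$ and $(t,1)$. Hence, for $\|t\|\ge1/(8q)$,
$$
(g(t)-T)^+\le8q\int_{|s-t|<1/(8q)}(g(s)-T)^+\,ds.
$$
For the points $t=y+j\alpha$ these arcs are disjoint modulo $1$. So $(g-T)^+$ contributes at most $8q\int_0^1(g-T)^+$. Let $T\to\infty$. ∎

Write $h_j=h(x+j\alpha)$ and $w_j=e^{h_j}$. Call $j$ a *barrier* at scale $n$ if $\|x+j\alpha\|<1/(8q)$. An interval of at most $q$ sites contains at most one barrier. Lemma 2.1 therefore gives
$$
h_j=o(q)\ \text{ if $j$ is not a barrier},\qquad
\rho(I)=L|I|+\max_{j\in I}h_j+o(q)\quad(1\le|I|\le q). \tag{2.3}
$$

**Lemma 2.2.** *For fixed $\kappa>0$, uniformly in $y$ as $|I|\to\infty$,*
$$
\ln|P_I(y,E+\mathrm i\kappa)|=\rho_y(I)+(L(E+\mathrm i\kappa)-L)|I|+o(|I|). \tag{2.4}
$$
*Moreover $L(E+\mathrm i\kappa)\downarrow L$ as $\kappa\downarrow0$. For every $\varepsilon>0$ and all $I$ and $y$,*
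$$
\ln|P_I(y,E)|\le\ln\|A_I(y,E)\|\le\rho_y(I)+\varepsilon|I|+C_\varepsilon. \tag{2.5}
$$

*Proof.* Let $z=E+\mathrm i\kappa$. All resolvents at $z$ have norm at most $1/\kappa$. Deleting an endpoint multiplies a determinant by a diagonal resolvent entry, so
$$
\ln\|A_I(y,z)\|=\ln|P_I(y,z)|+O_\kappa(1).
$$
Put $F_M(y)=\ln|P_{[0,M)}(y,z)|-\sum_{0\le j<M}h(y+j\alpha)$. Then $M^{-1}\int_0^1 F_M\to L(z)-\bar h$.

Cutting a bond is a perturbation of rank two and norm one. It changes $\ln|P_I|$ by at most $2\ln(1+1/\kappa)$, so
$$
|F_{M+M'}(y)-F_M(y)-F_{M'}(y+M\alpha)|\le C_\kappa.
$$
Since $F_1$ is bounded, each $F_M$ is bounded. It is continuous off a countable set, hence Riemann integrable. Cutting into blocks of length $M$ and using the rotation by $M\alpha$ gives
$$
\limsup_{M'\to\infty}\ \sup_y\Big|\frac{F_{M'}(y)}{M'}-\frac1M\int_0^1F_M\Big|\le\frac{C_\kappa}M.
$$
Letting $M\to\infty$ proves (2.4).

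The determinants have only real zeros in $z$, so $\|A_I(y,E+\mathrm i\kappa)\|_{\rm HS}$ is nondecreasing in $\kappa\ge0$. Exchanging the infima over $M$ and $\kappa$ gives $L(E+\mathrm i\kappa)\downarrow L$. The same monotonicity, together with (2.4) for small $\kappa$ and the boundedness of each $F_M$, gives (2.5). ∎

Since $\|A_I^{-1}\|=\|A_I\|$, every nonzero solution satisfies
$$
|u(j)-u(k)|\le d(j,k)+\varepsilon|j-k|+C_\varepsilon. \tag{2.6}
$$

## 3. Counting crossings

For a phase $y$ define
$$
\nu_I(y,E')=\#\{\text{eigenvalues of }H_I(y)\text{ greater than }E'\}+\sum_{j\in I}\lfloor y+j\alpha\rfloor,
$$
and put $\nu_I(y)=\nu_I(y,E)$.

**Lemma 3.1.** *The function $\nu_I$ is nondecreasing. Its Stieltjes measure $\mu_I$ is $1$-periodic and consists of $|I|$ unit atoms per period, counted with multiplicity. For $t>0$,*
$$
\#\{\text{eigenvalues of }H_I(y)\text{ in }(E-\gamma t,E+\gamma t)\}\le\mu_I((y-t,y+t)). \tag{3.1}
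$$
*For adjacent intervals $I,I'$ and a bounded open interval $X\subset\mathbb R$,*
$$
|\mu_{I\cup I'}(X)-\mu_I(X)-\mu_{I'}(X)|\le2,\qquad \mu_{I+m}(X)=\mu_I(X+m\alpha). \tag{3.2}
$$

*Proof.* Let $y<y'$, and let $D$ be the set of $j\in I$ with $\lfloor y'+j\alpha\rfloor>\lfloor y+j\alpha\rfloor$. On vectors vanishing on $D$, we have $H_I(y')\ge H_I(y)+\gamma(y'-y)$ as quadratic forms. By min-max, restricting to these vectors loses at most $|D|$ eigenvalues, while the sum of integer parts gains at least $|D|$. Thus
$$
\nu_I(y',E'+\gamma(y'-y))\ge\nu_I(y,E').
$$
In particular $\nu_I$ is nondecreasing. It is integer valued and $\nu_I(y+1)=\nu_I(y)+|I|$, which gives the description of $\mu_I$.

If $0<s<t$ and $y\pm s$ are phases, the same inequality gives
$$
\nu_I(y,E-\gamma s)-\nu_I(y,E+\gamma s)\le\nu_I(y+s)-\nu_I(y-s).
$$
Let $s\uparrow t$ to obtain (3.1).

A bond has one positive and one negative eigenvalue, so $|\nu_{I\cup I'}-\nu_I-\nu_{I'}|\le1$. Also $\nu_{I+m}(y)=\nu_I(y+m\alpha)$. These two facts give (3.2). ∎

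**Lemma 3.2.** *For every integer $M\ge1$ and bounded open interval $X$,*
$$
\mu_{[0,Mq)}(X)\le4+M\big\lceil2q(|X|+M|\eta|)\big\rceil.
$$

*Proof.* Let $I=[0,Mq)$, and let $X'$ be the convex hull of $X\cup(X-M\eta)$. For $0\le m<q$, (3.2) gives
$$
\begin{aligned}
\mu_I(X'+m\alpha)&\ge\mu_{[m,Mq)}(X')+\mu_{[0,m)}(X'+M\eta)-2\\
&\ge\mu_{[m,Mq)}(X)+\mu_{[0,m)}(X)-2\ \ge\ \mu_I(X)-4.
\end{aligned}
$$
By (2.1), the $q$ intervals $X'+m\alpha$ cover each point of $\mathbb R/\mathbb Z$ at most $\lceil2q|X'|\rceil$ times. Sum over $m$, and use that $\mu_I$ has mass $Mq$ per period. ∎

Put $I_+=[1,q-1]$, $\mu_+=\mu_{I_+}$ and $r=1/(4q)$. Call a phase $y$ *good* if its distance from $\operatorname{supp}\mu_+$ is at least $r/4$. Good phases exist, because $\mu_+$ has only $q-1$ atoms per period.

**Lemma 3.3.** *For good $y$,*
$$
\|(H_{I_+}(y)-E)^{-1}\|\le16q/\gamma,\qquad \ln|P_{I_+}(y,E)|=\rho_y(I_+)+o(q). \tag{3.3}
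$$
*Moreover $L(E+\mathrm i\kappa)\le L+C_\gamma\kappa$ for all $\kappa>0$.*

*Proof.* The resolvent bound follows from (3.1).

By Lemma 3.2 and (3.2), $\mu_+((y-t,y+t))\le9+4qt$. This measure vanishes for $t\le1/(16q)$, so it is at most $148qt$ for all $t>0$. By (3.1), the distances $e_1\le e_2\le\cdots$ from $E$ to the eigenvalues of $H_{I_+}(y)$ satisfy $e_i\ge\gamma i/(148q)$. Hence
$$
0\le\ln\frac{|P_{I_+}(y,E+\mathrm i\kappa)|}{|P_{I_+}(y,E)|}
=\frac12\sum_i\ln\Big(1+\frac{\kappa^2}{e_i^2}\Big)
\le\frac{74q}\gamma\int_0^\infty\ln\Big(1+\frac{\kappa^2}{s^2}\Big)ds=C_\gamma\kappa q.
$$
Together with (2.4) and (2.5), this gives for each fixed $\kappa$
$$
\big(L(E+\mathrm i\kappa)-L-C_\gamma\kappa\big)q-o(q)\le\ln|P_{I_+}(y,E)|-\rho_y(I_+)\le o(q).
$$
Comparing the two ends proves the bound on $L(E+\mathrm i\kappa)$. Letting $\kappa\downarrow0$ proves (3.3). ∎

Suppose $x+b\alpha$ is good, and let $G=(H_{(b,b+q)}(x)-E)^{-1}$. For $b<k<b+q$, every solution satisfies
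$$
\phi(k)=-G(k,b+1)\phi(b)-G(k,b+q-1)\phi(b+q). \tag{3.4}
$$
By Cramer's rule the two coefficients have moduli $|P_{(k,b+q)}/P_{(b,b+q)}|$ and $|P_{(b,k)}/P_{(b,b+q)}|$. So (2.5) and (3.3) give
$$
|\phi(k)|\le e^{o(q)}\max\big\{e^{-\rho(b,k]}|\phi(b)|,\ e^{-\rho[k,b+q)}|\phi(b+q)|\big\}. \tag{3.5}
$$

## 4. Reduction to a progression

In this section $\delta=\delta_f$, $\sigma:=L-\delta>0$, and $\phi\ne0$ is a polynomially bounded solution. By (2.2) and (1.1),
$$
\rho(I)\ge\tfrac12L|I|-C,\qquad \ln W_{n,\ell}\ge\ln\frac{q'}{1+|\ell|}-\delta q-o(q). \tag{4.1}
$$
Fix $k_0\in\{0,1\}$ with $\phi(k_0)\ne0$.

**Lemma 4.1.** *For each large $n$ there is an integer $a$ with the following properties.*

1. *With $y_0=x+a\alpha$, we have $\mu_+((y_0-r,y_0+r))=0$.*
2. *Let $J$ be the smallest interval containing $0$, $k_0$ and $a$. Then $|J|=o(q)$, and $\rho(I)=o(q)$ for every interval $I\subset J$. In particular $h_j=o(q)$ for $j\in J$.*

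*Proof.* The eigenvalue equation shows that $w_j|\phi(j)|$ is polynomially bounded. So (3.5) at $k=k_0$ provides $\omega=o(q)$ such that
$$
\min\{\rho[b,k_0],\ \rho[k_0,b+q]\}\le\omega
$$
whenever $x+b\alpha$ is good and $b<k_0<b+q$. We may assume $\omega\ge\rho(\{k_0\})$. Let $m\ge k_0$ be the largest integer with $\rho[k_0,m]\le\omega$. It exists by (4.1).

The $q$ arcs of radius $r$ centred at $x+a\alpha$, for $m-q<a\le m$, are disjoint modulo $1$. Since $\mu_+$ has $q-1$ atoms per period, one of these arcs contains no atom. Choose the corresponding $a$.

If $a\ge k_0$, then $\rho[k_0,a]\le\omega+C$ by (4.1). If $a<k_0$, then $a+q>m$, so $\rho[k_0,a+q]>\omega$ and therefore $\rho[a,k_0]\le\omega$. In both cases $\rho(J)\le o(q)$. Property 2 follows from (4.1) and the additivity of $\rho$. ∎

Fix a constant $\Lambda\ge2000$ and set
$$
N=\Big\lceil\frac{q'}{\Lambda q}\Big\rceil,\qquad a_\ell=a+\ell q,\qquad y_\ell=y_0+\ell\eta,\qquad \psi_\ell=\phi(a_\ell).
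$$
Note that $y_\ell\equiv x+a_\ell\alpha\pmod1$. If $N\ge2$, then $q'>\Lambda q$ and $N<2q'/(\Lambda q)$, so
$$
(N+10)|\eta|<\frac{12}{\Lambda q}<\frac r{32}. \tag{4.2}
$$
Whether $N=1$ or $N\ge2$, the phases $y_\ell$ with $0\le\ell<N$ are therefore good. Apply (3.5) to $\phi(k)$ and $\phi(k-1)$; a value at an endpoint of the box needs no estimate. For $0\le\ell<N$ and $a_\ell<k\le a_{\ell+1}$ we obtain
$$
u(k)\le\max\big\{\ln|\psi_\ell|-\rho(a_\ell,k),\ \ln|\psi_{\ell+1}|-\rho[k,a_{\ell+1})\big\}+o(q). \tag{4.3}
$$

**For the rest of this section assume $N\ge2$.** Put $I_-=[-q+1,-1]$. If $|y-y_0|<r/2$, then both $y$ and $y-\eta$ are good. Since $H_{I_-}(y)$ is a translate of $H_{I_+}(y-\eta)$, the matrices $G_\pm(y)=(H_{I_\pm}(y)-E)^{-1}$ have norm at most $16q/\gamma$. Define
$$
v(y)=f(y)-E-G_+(y)(1,1)-G_-(y)(-1,-1),\qquad \tau(y)=-G_+(y)(1,q-1).
$$
By (3.3) and (2.2),
$$
|\tau(y)|=|P_{I_+}(y,E)|^{-1}=e^{-\rho_y(I_+)+o(q)}\le e^{-Lq+o(q)}. \tag{4.4}
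$$
Write $v_\ell=v(y_\ell)$ and $\tau_\ell=\tau(y_\ell)$. Substituting (3.4) into the eigenvalue equation at $a_\ell$ gives the exact relation
$$
\tau_{\ell-1}\psi_{\ell-1}+v_\ell\psi_\ell+\tau_\ell\psi_{\ell+1}=0\qquad(0\le\ell<N). \tag{4.5}
$$

**Lemma 4.2.** *For $-1\le\ell<N$, we have $|\tau_\ell|\le\dfrac{1+|\ell|}{q'}\,e^{-\sigma q+o(q)}$.*

*Proof.* By (2.1) and (4.2),
$$
\|j\alpha\|>\frac1{4q}\qquad\text{if }|j|\le(N+3)q\text{ and }q\nmid j. \tag{4.6}
$$
Hence all barriers in $[-2q,(N+1)q]$ lie in a single residue class $\mathcal B$ modulo $q$. If there are no barriers, choose any class.

Suppose first that $\mathcal B\cap J=\emptyset$. Then $(a_\ell,a_{\ell+1})$ and $[\ell q,(\ell+1)q)$ contain the same element of $\mathcal B$. By (2.3),
$$
\rho(a_\ell,a_{\ell+1})=Lq+\ln W_{n,\ell}+o(q).
$$
Now use (4.4) and (4.1).

Suppose instead that $j\in\mathcal B\cap J$. Then $h_j=o(q)$, and $j$ is the only possible barrier in whichever of $[-q,0)$ and $[0,q)$ contains it. So $\ln W_{n,-1}=o(q)$ or $\ln W_{n,0}=o(q)$. By (4.1), $\ln q'\le\delta q+o(q)$, and the last bound in (4.4) suffices. ∎

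Let $I_*=[-q+1,q-1]$ and $\mu_*=\mu_{I_*}$. Whenever $H_{I_*}(y)-E$ is invertible, the $(0,0)$ entry of its inverse is $1/v(y)$. Thus (3.1) gives
$$
|v(y)|\ge\gamma\operatorname{dist}(y,\operatorname{supp}\mu_*). \tag{4.7}
$$

**Lemma 4.3.** *For large $n$, the interval $X_1=(y_0-r/8,y_0+r/8)$ satisfies $\mu_*(X_1)\le1$.*

*Proof.* We use the inertia formula: the number of positive eigenvalues of a Hermitian matrix equals that of an invertible principal block plus that of its Schur complement. On $X_2=(y_0-r/2,y_0+r/2)$ it gives
$$
\nu_{I_*}(y)=\nu_{I_-}(y)+\nu_{I_+}(y)+\lfloor y\rfloor+\mathbf 1_{\{v(y)>0\}}.
$$
The first two terms are constant on $X_2$, so $\mu_*(X_2)\le2$.

Suppose that $\mu_*(X_1)=2$. Then $X_2\setminus X_1$ contains no atom of $\mu_*$. Moreover, for phases $s,s'\in X_2$ lying respectively to the left and to the right of $X_1$, the formula forces
$$
\lfloor s'\rfloor-\lfloor s\rfloor=1,\qquad v(s)\le0<v(s').
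$$
Let $I=[1,10q)$. Choose phases $y^\pm$ within $r/32$ of $y_0\pm r/4$ that are not atoms of $\mu_I$. By (4.2) and (4.7),
$$
\pm v(y^\pm+i\eta)\ge\gamma r/16\qquad(0\le i\le10).
$$

Take the Schur complement of $H_I(y^\pm)-E$ on the nine sites $q,2q,\dots,9q$. It is a Jacobi matrix with diagonal entries $v(y^\pm+i\eta)$ and off-diagonal entries $\tau(y^\pm+i\eta)$. By (4.4), it is negative definite at $y^-$ and positive definite at $y^+$.

Between $y^-$ and $y^+$, the function $\nu_I$ therefore gains $9$ from the Schur complement. It gains another $9$ from the integer parts at the nine sites, and nothing from the ten remaining blocks. So $\mu_I((y^-,y^+))=18$, and (3.2) gives $\mu_{[0,10q)}((y^-,y^+))\ge16$.

But $y^+-y^-+10|\eta|<r$, so Lemma 3.2 bounds this measure by $14$. This is a contradiction. ∎

**Lemma 4.4.** *We have $\ln|\psi_0|=o(q)$ and $|v_0|=o(1/q')$. For large $n$,*
$$
|v_\ell|\ge\frac{\gamma\ell}{4q'}\qquad(1\le\ell\le N).
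$$

*Proof.* The bound $|\psi_0|\le e^{o(q)}$ follows from polynomial growth. The reverse bound is clear if $a=k_0$. Otherwise apply (3.5) at $k_0$, in whichever of the boxes $(a_{-1},a_0)$ and $(a_0,a_1)$ contains it. The term from the far endpoint tends to zero, and the other term is at most $e^{o(q)}|\psi_0|$. So $|\psi_0|\ge e^{-o(q)}$.

Now (4.5) at $\ell=0$ and Lemma 4.2 give $|v_0|\le e^{-\sigma q+o(q)}/q'$. By (4.7), $\mu_*$ has an atom within $|\eta|/2$ of $y_0$. By Lemma 4.3 it is the only atom in $X_1$. Together with (4.2), this gives $\operatorname{dist}(y_\ell,\operatorname{supp}\mu_*)\ge\ell|\eta|/2$. Apply (4.7) again. ∎

Lemmas 4.2 and 4.4 provide $\zeta=e^{-\sigma q+o(q)}<\frac12$ such that, for $0<\ell<N$,
$$
|\tau_{\ell-1}|+|\tau_\ell|\le\zeta|v_\ell|,\qquad |\psi_\ell|\le\zeta\max\{|\psi_{\ell-1}|,|\psi_{\ell+1}|\}. \tag{4.8}
$$
Starting from any nonzero $\psi_\ell$, move repeatedly to the neighbour of larger modulus. The moduli increase strictly, so the path never turns back and it ends at $0$ or $N$. Hence
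$$
|\psi_\ell|\le\max\{\zeta^\ell|\psi_0|,\ \zeta^{N-\ell}|\psi_N|\}\qquad(0\le\ell\le N). \tag{4.9}
$$
When $N=1$, (4.9) holds trivially, say with $\zeta=e^{-\sigma q}$.

## 5. Proof of Theorem 1

The reflection $j\mapsto-1-j$ replaces $(\alpha,x)$ by $(-\alpha,x-\alpha)$. It replaces $W_{n,\ell}$ by $W_{n,-1-\ell}$, $u(k)$ by $u(-k)$, and $\Phi(k)$ by $\Phi(-k)$. It preserves $L$ and $\delta_f$. So here and in Theorem 3 it suffices to consider $k\to+\infty$.

Given a large $k$, choose the scale $n$ by
$$
q\le4\Lambda k<q'. \tag{5.1}
$$
Then $q=O(k)$, $Nq>4k$ and $a_0<k<a_N$. Choose $\ell$ with $a_\ell<k\le a_{\ell+1}$. By (4.3) and (2.2),
$$
u(k)\le\max_{i\in\{\ell,\ell+1\}}\big(\ln|\psi_i|-L|k-iq|\big)+o(k).
$$
Insert (4.9), and use $\sigma\le L$ and the polynomial bounds on $\psi_0$ and $\psi_N$. This gives
$$
u(k)\le\max\{-\sigma k+o(k),\ -\sigma(Nq-k)+o(Nq)\}\le-\sigma k+o(k).
$$
Pure point spectrum on $\{L>\delta_f\}$ follows from Schnol's theorem. ∎

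## 6. Proofs of Proposition 4 and Theorem 2

Under (P), $\vartheta=\arctan f$ extends from $(0,1)$ to a Lipschitz function on $\mathbb R$ with $\vartheta(t+1)=\vartheta(t)+\pi$. Since $1/w=|\cos\vartheta|$, for all $s,t\notin\mathbb Z$ we have
$$
\Big|\frac1{w(s)}-\frac1{w(t)}\Big|\le C|s-t|,\qquad \frac1{w(t)}\le C\|t\|,\qquad |f(s)-f(t)|\le C|s-t|\,w(s)w(t). \tag{6.1}
$$
In particular $f\notin L^1(0,1)$.

### Proof of Proposition 4

(i) By (6.1), $1/W_{n,\ell}\le1/W_{n,0}+C|\ell|/q'$. Insert this in (1.1).

(ii) Let $D_n=\min_{0\le j<q}\|x+j\alpha\|$. Comparing $\alpha$ with $p_n/q_n$ gives
$$
\big|D_n-\|qx\|/q\big|<1/q'.
$$
Since $W_{n,0}\asymp D_n^{-s}$ and $s\ge1$, the quantities $\ln^+(q'/W_{n,0})$ and $\ln^+(q'\|qx\|^s)$ differ by $O(\ln q)$.

(iii) Suppose $w(t)\ge c\|t\|^{-s}$ with $0<s\le1$. Then $1/W_{n,\ell}\le C(D_n+|\ell|/q')^s$, so
$$
\frac{q'}{(1+|\ell|)W_{n,\ell}}\le C(q')^{1-s}(1+q'\|qx\|)^s.
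$$
This gives both claims, since under (P) we may take $s=1$.

(iv) There are uncountably many numbers $x=\sum_{i\ge1}e_i(q_i\alpha-p_i)$ with $e_i\in\{0,1\}$. Because $q_{i+2}\ge2q_i$, each of them satisfies
$$
\|q_nx\|\le\frac1{q_{n+1}}\sum_{i<n}q_i+q_n\sum_{i\ge n}\frac1{q_{i+1}}\le\frac{8q_n}{q_{n+1}}.
$$
So $\delta_{\rm Mar}=0$ for these numbers, and all but countably many of them are phases. The condition $\delta_{\rm Mar}=0$ is invariant under adding elements of $\mathbb Z+\alpha\mathbb Z$, which gives density. ∎

### Proof of Theorem 2(a)

Let $z=E+\mathrm i\kappa$ and $V_j=f(y+j\alpha)$. Put $m_{-1}=0$ and $m_j=P_{[0,j)}(y,z)/P_{[0,j]}(y,z)$ for $j\ge0$. Let $Y_j=\kappa+\operatorname{Im}m_j$. The recursion $1/m_j=V_j-z-m_{j-1}$ gives
$$
\operatorname{Im}m_j=|m_j|^2Y_{j-1}>0,\qquad |m_j|\le1/Y_{j-1}\le1/\kappa.
$$
Consequently
$$
2\ln|P_{[0,M)}(y,z)|=\sum_{j=0}^{M-1}\ln\frac{Y_{j-1}}{Y_j-\kappa}
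=\sum_{j=0}^{M-1}\ln\frac{Y_j}{Y_j-\kappa}+O_\kappa(1)
\ge\kappa\sum_{j=0}^{M-1}\frac1{Y_j}-O_\kappa(1).
$$
The real part of the recursion gives $|V_j-E|\le1/\operatorname{Im}m_j+|m_{j-1}|$. So for $j\ge1$,
$$
\min\{|V_j-E|,1/\kappa\}\le\frac2{Y_j}+\frac1{Y_{j-2}}.
$$
Sum over $j$, integrate in $y$, divide by $M$ and let $M\to\infty$. We get
$$
\int_0^1\min\{|f-E|,1/\kappa\}\le\frac{6L(E+\mathrm i\kappa)}\kappa.
$$
If $L(E)=0$, the right side is at most $6C_\gamma$ by Lemma 3.3. Letting $\kappa\downarrow0$ then gives $f\in L^1(0,1)$. ∎

### Proof of Theorem 2(b) and (c)

Let $\phi$ be an eigenfunction with $\|U(0)\|=1$.

*Suppose first that $\delta_f>0$.* By Proposition 4(i), we may pass to scales along which $\delta_n:=q^{-1}\ln(q'/W_{n,0})\to\delta_f$. For $\ell=0,\pm1$, let $T_\ell$ be the transfer matrix across $[\ell q,(\ell+1)q)$, and let $\Pi_\ell$ be the product of the $w_j$ over this interval.

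The number $|\eta|W_{n,0}$ is exponentially small in $q$. By (6.1), this implies $\Pi_{\pm1}/\Pi_0\to1$. It also implies $\|x+j\alpha\|>|\eta|$ for $0\le j<q$, so shifting these points by $\pm\eta$ crosses no integer.

The one-step matrix divided by $w$ is Lipschitz on $(0,1)$. Telescoping and (2.5) therefore give
$$
\|T_{\pm1}/\Pi_{\pm1}-T_0/\Pi_0\|\le e^{(L-\bar h)q+o(q)}/q'.
$$
By (2.3), $\Pi_0=W_{n,0}\,e^{\bar hq+o(q)}$. Thus
$$
T_{\pm1}=\lambda_\pm(T_0+\mathcal E_\pm),\qquad \lambda_\pm\to1,\qquad \|\mathcal E_\pm\|\le\xi:=e^{(L-\delta_n)q+o(q)}.
$$

Put $b_\ell=\|U(\ell q)\|$. On $2\times2$ matrices the adjugate is a linear isometry, and it equals the inverse when the determinant is $1$. Hence, for large $n$,
$$
\|T_0^{-1}U(0)\|\le2b_{-1}+\xi,\qquad \|T_0U(q)\|\le2b_2+\xi b_1.
$$
Apply the identity $T_0+T_0^{-1}=(\operatorname{tr}T_0)\,\mathrm{Id}$ first to $U(0)$ and then to $U(q)$. This gives
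$$
|\operatorname{tr}T_0|\le b_1+2b_{-1}+\xi,\qquad 1\le(b_1+2b_{-1}+2\xi)b_1+2b_2.
$$
Since $b_{\pm1},b_2\to0$, we have $\xi b_1\ge\frac14$ for large $n$. That is,
$$
u(q)\ge(\delta_n-L)q-o(q).
$$
It follows that $L\ge\delta_f$ and $\limsup u(k)/|k|\ge\delta_f-L$.

*Suppose now that $\delta_f=0$.* One of the intervals $[-\lfloor q/2\rfloor,0)$ and $[0,\lfloor q/2\rfloor)$ contains no barrier. By (2.3) and (2.6), $u(k)\ge-L|k|-o(q)$ for one of $k=\pm\lfloor q/2\rfloor$. So the same two conclusions hold.

The reverse inequality in (c) is Theorem 1 when $L>\delta_f$, and is trivial when $L=\delta_f$. This proves (c).

We have also shown that there are no eigenvalues in $\{L<\delta_f\}$. The potential is unbounded on both half-lines, so there is no absolutely continuous spectrum [SS]. Together with Theorem 1, this proves (b). ∎

## 7. Proof of Theorem 3

We keep the notation of Section 4, take $k>0$, and choose the scale by (5.1). Put
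$$
R(j)=-\sum_{i=1}^j\ln|2\sin\pi i\alpha|,\qquad S(j)=\rho[0,j)-R(j),\qquad R_\ell=\sum_{i=1}^\ell\ln\frac{q'}i.
$$
Then $\Phi(k)=\min_{j\ge k}\big(S(j)+\rho[k,j)\big)$.

Apply Lemma 2.1 to $-\ln|\sin\pi t|$, whose integral is $\ln2$. By (2.1) and (4.6), only the multiples $iq$ are omitted, and each contributes $\ln(q'/i)+O(1)$. Therefore
$$
R(j)=R_{\lfloor j/q\rfloor}+o(j+q). \tag{7.1}
$$
This holds for $0\le j<q$ at every scale, and for $0\le j<(N+1)q$ when $N\ge2$.

By (2.3), $\rho[0,k)\ge Lk+\sum_{0\le i<\lfloor k/q\rfloor}\ln W_{n,i}-o(k)$. With (4.1) and (7.1), this gives
$$
S(k)\ge\sigma k-o(k). \tag{7.2}
$$
In particular the minimum defining $\Phi(k)$ is attained, and $\Phi(k)\ge\sigma k-o(k)$.

**Lemma 7.1.** *If $\Lambda$ is large enough, then as $k\to+\infty$,*
$$
u(k)\ge-(1+o(1))S(k). \tag{7.3}
$$
*Moreover $K=K(k):=a_N$ satisfies $K\ge2k$, and*
$$
u(k)\le\max\big\{-\Phi(k)+o(k),\ u(K)-\rho[k,K)+o(K)\big\}. \tag{7.4}
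$$

*Proof.* The bound $K\ge2k$ follows from $Nq>4k$ and $a=o(q)$.

If $N=1$, then $k<q$, so $S(k)=\rho[0,k)+o(k)$. In this case (7.3) follows from (2.6) and (7.2). Inequality (7.4) follows from (4.3), Lemma 4.1 and $\Phi(k)\le S(k)$. From now on assume $N\ge2$.

*Step 1: two-sided bounds on the coefficients.* The definition of $v_0$ and Lemma 4.4 give $w(y_0)\le C_1q$ for large $n$, with $C_1$ independent of $\Lambda$. By (6.1) and (4.2), we can fix $\Lambda$ so large that
$$
w(y_\ell)\le2C_1q\qquad(0\le\ell\le N). \tag{7.5}
$$
Let $V(y)$ be the diagonal part of $H_{I_\pm}(y)$. Since the hopping part has norm at most $2$,
$$
\|(V(y)-\mathrm i)G_\pm(y)\|\le1+(3+|E|)\|G_\pm(y)\|\le Cq.
$$
The resolvent identity and the last inequality in (6.1) give $\|G_\pm(y_\ell)-G_\pm(y_0)\|\le Cq^2\ell|\eta|$. By (7.5) and (6.1), $|f(y_\ell)-f(y_0)|$ obeys the same bound. Together with Lemma 4.4 and (4.4), we conclude that
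$$
|v_\ell|=\frac\ell{q'}e^{o(q)}\quad(1\le\ell\le N),\qquad
|\tau_\ell|=e^{-\rho[a_\ell,a_{\ell+1})+o(q)}\quad(0\le\ell<N). \tag{7.6}
$$
Put $S_\ell=\rho[a_0,a_\ell)-R_\ell$. For $0<\ell<N$, (7.6) and (4.8) give
$$
S_\ell-S_{\ell-1}=\ln|v_\ell/\tau_{\ell-1}|+o(q)\ge\sigma q-o(q). \tag{7.7}
$$
Also $R_N\le N\ln(eq'/N)\le N\ln(e\Lambda q)=o(K)$.

*Step 2: upper bounds on the progression.* Let $\ell_*$ be the least $\ell\in[1,N-1]$ with $|\psi_{\ell+1}|>|\psi_\ell|$. If there is none, put $\ell_*=N$.

For $0<\ell<\ell_*$ we have $|\tau_\ell\psi_{\ell+1}|\le\frac12|v_\ell\psi_\ell|$ by (4.8). So, by (4.5), $|v_\ell\psi_\ell|$ and $|\tau_{\ell-1}\psi_{\ell-1}|$ agree within a factor $2$. With (7.7) and Lemma 4.4, this gives
$$
\ln|\psi_\ell|=-S_\ell+o((\ell+1)q)\qquad(0\le\ell<\ell_*). \tag{7.8}
$$

By (4.8) and induction, $|\psi_\ell|$ is strictly increasing on $[\ell_*,N]$. So $|v_\ell\psi_\ell|\le2|\tau_\ell\psi_{\ell+1}|$ for $\ell_*<\ell<N$. At $\ell=\ell_*<N$ we use
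$$
|v_\ell\psi_\ell|\le2\max\{|\tau_{\ell-1}\psi_{\ell-1}|,|\tau_\ell\psi_{\ell+1}|\}.
$$
Multiply these inequalities, and use (7.6), (7.8) and $R_N=o(K)$. For all $0\le\ell\le N$ we get
$$
\ln|\psi_\ell|\le\max\big\{-S_\ell+o((\ell+1)q),\ u(K)-\rho[a_\ell,K)+o(K)\big\}. \tag{7.9}
$$

*Step 3: lower bounds on the progression.* We claim that
$$
u(a_\ell)\ge-(1+o(1))S_\ell-o(q)\qquad(0\le\ell<N/4). \tag{7.10}
$$
For $\ell<\ell_*$ this follows from (7.8) and (7.7). So suppose that $\ell_*<N/4$.

Equation (4.5) at $\ell_*$ gives $|\tau_{\ell_*-1}\psi_{\ell_*-1}|\le2|v_{\ell_*}||\psi_{\ell_*+1}|$. Hence
$$
\ln|\psi_{\ell_*+1}|\ge-S_{\ell_*}-o(\ell_*q). \tag{7.11}
$$
Both $|\psi_\ell|$ and $S_\ell$ increase beyond $\ell_*$, so (7.10) follows for $\ell>\ell_*$.

It remains to treat $\ell=\ell_*$. Since $\ell_*+1<N/2$, (4.8) gives $|\psi_{\ell_*+1}|\le\zeta^{N/2}|\psi_N|$. Comparing with (7.11), we find $S_{\ell_*}\ge\sigma Nq/3\ge\sigma q'/(3\Lambda)$. Thus $\ln q'=o(S_{\ell_*})$. Now (2.6), applied from $a_{\ell_*-1}$, and (7.8) give
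$$
u(a_{\ell_*})\ge-S_{\ell_*}-\ln q'-o(\ell_*q)=-(1+o(1))S_{\ell_*}.
$$

*Step 4: passing between $a_i$ and $iq$.* A barrier may lie between these two sites. We show that it is then either low or next to a negligible resonance.

Let $B_i=\max_{j\in J}h_{j+iq}$. By Lemma 4.1 and (6.1), $e^{-o(q)}\le e^{-B_i}+Ci/q'$. So there is $\omega'=o(q)$ with
$$
\min\{B_i,\ \ln(q'/i)\}\le\omega'\qquad(1\le i\le N).
$$
For $0\le i\le N$, let $\bar\imath$ be the largest integer in $[1,i]$ with $\ln(q'/\bar\imath)>\omega'$. If there is none, put $\bar\imath=0$. By (2.3) and Lemma 4.1,
$$
R_i=R_{\bar\imath}+o(iq),\qquad \rho(I)=o(q)\ \text{ for every interval }I\subset J+\bar\imath q. \tag{7.12}
$$

*Step 5: proof of (7.3).* Take $i=\lfloor k/q\rfloor$, so that $i<N/4$. By (7.1), (7.12) and (2.6),
$$
S(k)=S_{\bar\imath}+\rho[\bar\imath q,k)+o(k),\qquad
u(k)\ge u(a_{\bar\imath})-\rho[\bar\imath q,k)-o(k).
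$$
Here $0\le S_{\bar\imath}\le S(k)+o(k)$. So (7.10) and (7.2) give (7.3).

*Step 6: proof of (7.4).* Choose $\ell$ with $a_\ell<k\le a_{\ell+1}$. By (4.3) and (7.5), for some $i\in\{\ell,\ell+1\}$,
$$
u(k)\le\ln|\psi_i|-d(a_i,k)+o(k).
$$
Insert (7.9). By (4.1), $\rho[a_i,K)+d(a_i,k)\ge\rho[k,K)-2C$. So the second term of (7.9) gives the second term of (7.4).

For the first term of (7.9), put $j=\max(k,a_i)$ and $j'=\max(j,\bar\imath q)$. Then $[j,j')\subset J+\bar\imath q$, so $\rho[j,j')=o(q)$. Also $R(j')\ge R_i-o(k)$ by (7.1) and (7.12). Hence
$$
\begin{aligned}
S_i+d(a_i,k)&=\rho[0,j)+\rho[k,j)-R_i+o(q)\\
&\ge S(j')+\rho[k,j')-o(k)\ \ge\ \Phi(k)-o(k).
\end{aligned}
$$
This gives the first term of (7.4). ∎

**The lower bound in Theorem 3.** Let $j\ge k$ attain the minimum in $\Phi(k)$. By (7.2) and (4.1), both $j$ and $S(j)$ are $O(\Phi(k))$. So (2.6), and (7.3) at the site $j$, give
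$$
u(k)\ge u(j)-\rho[k,j)-o(j)\ge-(1+o(1))\Phi(k).
$$

**The upper bound in Theorem 3.** Fix $0<\varepsilon<\sigma/6$. Take $k$ so large that, at $k$ and at all later sites, the two errors in (7.4) are at most $\varepsilon$ times their arguments. Define $k^{(0)}=k$ and $k^{(p+1)}=K(k^{(p)})$, so that $k^{(p+1)}\ge2k^{(p)}$.

If the second term is the maximum in (7.4) at each of $k^{(0)},\dots,k^{(p-1)}$, then
$$
u(k)\le u(k^{(p)})-\rho[k,k^{(p)})+2\varepsilon k^{(p)}.
$$
By (4.1) the right side tends to $-\infty$ as $p\to\infty$, whereas $u(k)$ is finite. So there is a first $p$ at which the first term is the maximum. For this $p$,
$$
u(k)\le-D+3\varepsilon k^{(p)},\qquad D:=\Phi(k^{(p)})+\rho[k,k^{(p)}).
$$
By additivity of $\rho$, the number $D$ is the minimum of $S(j)+\rho[k,j)$ over $j\ge k^{(p)}$. Hence $D\ge\Phi(k)$. For large $k$, (7.2) also gives $D\ge\sigma k^{(p)}/2$. Therefore
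$$
u(k)\le-(1-6\varepsilon/\sigma)\Phi(k).
$$
Since $\varepsilon$ is arbitrary, Theorem 3 follows. ∎

**Derivation of (1.3).** For the Maryland model, $h(t)+\ln|2\sin\pi t|$ extends to a continuous periodic function with mean $\bar h$. Hence $\rho(I)=L|I|-\sum_{i\in I}\ln c_i+o(|I|)$, uniformly in the position of $I$. This substitution changes the $j$-th term in $\Phi(k)$ by $o(j)$, which is a relative error $o(1)$ by (7.2). ∎

## References

[AJ] A. Avila, S. Jitomirskaya, *The Ten Martini Problem*, Ann. of Math. 170 (2009), 303–342.

[B] Yu. M. Berezanskii, *Expansions in Eigenfunctions of Selfadjoint Operators*, AMS, 1968.

[C] H. Cao, *Arithmetic localization for quasiperiodic long-range operators with monotone potentials*, arXiv:2610.39448.

[HJY] R. Han, S. Jitomirskaya, F. Yang, *Anti-resonances and sharp analysis of Maryland localization for all parameters*, arXiv:2205.04021.

[JK1] S. Jitomirskaya, I. Kachkovskiy, *Sharp arithmetic localization for quasiperiodic operators with monotone potentials*, arXiv:2407.00703.

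[JK2] S. Jitomirskaya, I. Kachkovskiy, *Sharp arithmetic delocalization for quasiperiodic operators with potentials of semi-bounded variation*, arXiv:2408.16935.

[JL1] S. Jitomirskaya, W. Liu, *Arithmetic spectral transitions for the Maryland model*, Comm. Pure Appl. Math. 70 (2017), 1025–1051.

[JL2] S. Jitomirskaya, W. Liu, *Universal hierarchical structure of quasiperiodic eigenfunctions*, Ann. of Math. 187 (2018), 721–776.

[JLS] S. Jitomirskaya, N. Levi, T. Stoiber, *(Sharp arithmetic) localization beyond transversality*, arXiv:2610.17139.

[JS] S. Jitomirskaya, T. Stoiber, *Large gaps and the ten martini problem for monotone quasiperiodic Schrödinger operators*, arXiv:2611.21544.

[JY] S. Jitomirskaya, F. Yang, *Singular continuous spectrum for singular potentials*, Comm. Math. Phys. 351 (2017), 1127–1135.

[K] I. Kachkovskiy, *Localization for quasiperiodic operators with unbounded monotone potentials*, J. Funct. Anal. 277 (2019), 3467–3490.

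[S] B. Simon, *Kotani theory for one dimensional stochastic Jacobi matrices*, Comm. Math. Phys. 89 (1983), 227–234.

[SS] B. Simon, T. Spencer, *Trace class perturbations and the absence of absolutely continuous spectra*, Comm. Math. Phys. 125 (1989), 113–125.
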